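\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
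\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\slS}{\mathrm{sl}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The real Stable Adams Conjecture]{The real Stable Adams Conjecture and the fiber of the $J$-homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55Q50, 55P47, 55N15, 19A22}
\keywords{stable Adams conjecture, real K-theory, Picard spectrum, cokernel of $J$}

\begin{abstract}
We decide the Stable Adams Conjecture for real $K$-theory. At the prime $2$, the maps of spectra $J\circ\psi^k$ and $J$ are homotopic if and only if $k\equiv\pm1 \pmod 8$. For the other $k$ their difference is an explicit class of order $2$. This class survives on every connective cover of $ko$, and it dies when a cube root of unity is adjoined to the sphere. From the formula we obtain, at every prime, a presentation of the Picard spectrum of the complete sphere as a pushout of spectra built additively from the sphere and $K$-theory. In particular, the additive and multiplicative cokernels of $J$ are equivalent spectra, and there is a fibration of infinite loop spaces $BU\to G/O\to IBO$ of the kind sought by Miller and Priddy.
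\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Adams Conjecture \cite{Adams1}, proved by Quillen \cite{Quillen} and Sullivan \cite{Sul}, says that $\psi^k$ does not change the stable spherical fibration of a real vector bundle once $k$ is inverted. Its stable form asks for a homotopy $J\circ\psi^k\simeq J$ of maps of spectra. For complex $K$-theory, such a homotopy is the main theorem of Friedlander's paper \cite{F23}. We treat real $K$-theory, the setting of the original conjecture.

Fix a prime $\ell$ and complete all spectra at $\ell$. Write $J:ko\to\pic(\bS)$ for the real $J$-homomorphism to the Picard spectrum of the sphere. The following is our main theorem, proved in Section \ref{sec:stable}. The class $\theta$ in its statement is given by an explicit formula in Definition \ref{defn:theta}.

\begin{thm}\label{thm:main}
Let $\ell=2$ and $k\in\bZ_2^\times$. In the group of homotopy classes of maps of spectra $ko\to\pic(\bS)$,
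$$J\circ\psi^k\ =\ \begin{cases} J & \text{if } k\equiv\pm1 \pmod 8,\\ J+\theta & \text{if } k\equiv\pm3\pmod 8.\end{cases}$$
The class $\theta$ has order $2$, and its restriction to $\tau_{\ge n}ko$ is nonzero for every $n$. It vanishes on $ku$, and it vanishes after base change to the spherical Witt vectors $\bS[\omega]$ of $\bF_4$.

If $\ell$ is odd, then $J\circ\psi^k=J$ for every $k\in\bZ_\ell^\times$.
\end{thm}

The last sentence is a formal consequence of the complex case. At $\ell=2$, restricting to $ku$ and to the components indexed by $\bZ\subset\bZ_2$ gives back the theorem of \cite{F23}. There is also an oriented version, for which no completion is needed.

\begin{cor}\label{cor:local}
Let $k$ be a positive integer and let $n\ge2$. The maps of uncompleted spectra $J,\ J\circ\psi^k:(\tau_{\ge n}ko)[1/k]\to bsg[1/k]$ are homotopic if and only if $k$ is even or $k\equiv\pm1\pmod 8$.
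\end{cor}

Classically, the Adams Conjecture is the main step in determining the space $G/O$. One wants its stable form to determine the spectrum $g/o=\fib(J)$, and our second theorem, proved in Section \ref{sec:fiber}, does so. Let $k$ be a positive integer which topologically generates $\bZ_\ell^\times/\{\pm1\}$. Put $o=\Sigma^{-1}\tau_{\ge1}ko$, and let $j$ be the connective cover of the $K(1)$-local sphere. There is a fiber sequence $o\xrightarrow{\iota}j\to ko$ with connecting map $\psi^k-1$. Let $\kappa$ be the composite
$$\kappa:\ ko\xrightarrow{\ \eta\ }o\xrightarrow{\ \iota\ }j\longrightarrow j/\bS .$$

\begin{thm}\label{thm:square}
For every prime $\ell$ there is a homotopy cartesian square of spectra
$$\xymatrix{ko\ar[r]^-{\psi^k-1}\ar[d]_\kappa & ko\ar[d]^J\\ j/\bS\ar[r]^-\delta & \pic(\bS).}$$
Thus $g/o\simeq\fib(\kappa)$, and $\pic(\bS)$ is the pushout of $\psi^k-1$ and $\kappa$.
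\end{thm}

Let $ibo$ be the fiber of the unit $\bS\to ko$. Let $c$ and $c_\otimes$ be the connected covers of the fibers of $\bS\to L_{K(1)}\bS$ and of $gl_1\bS\to gl_1L_{K(1)}\bS$. These are the additive and the multiplicative cokernel of $J$.

\begin{cor}\label{cor:structure}
\begin{enumerate}
\item There is a fiber sequence of spectra $ku\to g/o\to ibo$. Hence there is a fibration of $\ell$-complete infinite loop spaces $BU\to G/O\to IBO$ in which $G/O$ has its standard structure.
\item The spectra $c$ and $c_\otimes$ are equivalent.
\item If $\ell$ is odd, then $\pic(\bS)\simeq\cofib(\psi^k-1:ko\to ko)\oplus j/\bS$.
\end{enumerate}
\end{cor}

We describe the earlier work. The complex conjecture goes back to \cite{F80}, whose treatment of orientations is corrected in \cite{F23}. The most recent treatments are \cite{F26} and the $\ell$-local theorem of Bhattacharya and Kitchloo \cite{BK}. Clausen \cite{Clausen} gives a short proof of the Galois invariance of the complex $J$-homomorphism on $K(\bC)$.

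In the real case, Madsen showed that no $2$-local solution $BSO\to G/O$ of the Adams Conjecture for $\psi^3$ is an $H$-map (see \cite{Madsen} and \cite[Part II]{CLM}). His obstruction starts from the bottom homology of $BSO$. Theorem \ref{thm:no-H} shows that passing to connective covers never removes it. Miller and Priddy \cite{MP} constructed an infinite loop fibration $BU\to X\to IBO$, where $X$ is $G/O$ with a possibly different infinite loop structure. They formulated a stable real Adams Conjecture which would imply that this structure is the standard one. At odd primes, Tornehave split $SG$ as an infinite loop space, with one factor $\Omega^\infty c_\otimes$ \cite[Ch.\ VIII]{May}. Recent information about maps into the units of the sphere is due to Carmeli \cite{Car1,Car2}. We know of no earlier proof of the positive part of Theorem \ref{thm:main} at $2$, or of Theorem \ref{thm:square} at any prime.

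The proof of Theorem \ref{thm:main} follows Sullivan in realizing $\psi^k$ by an automorphism of $\bC$. Such an automorphism does not act on real vector spaces, but it acts on complex quadratic spaces, and the sphere of a Euclidean space is the vanishing cycle of the complexified form. The difficulty is that the Thom--Sebastiani equivalence for vanishing cycles is not algebraic. The key ingredient, Theorem \ref{thm:galois}, says that it becomes Galois invariant after taking sections over a circle. We prove this by a localization for additive convolution, an idea familiar from exponential Hodge structures \cite{KS}. To recover a sphere one must then choose an augmentation of the cochain algebra $\bS^{S^1}$. By Mandell's theorem \cite{Mandell} these augmentations differ only by Frobenius twists, a phenomenon studied by Yuan \cite{Yuan}. The twist produces $\theta$.

The formula for $\theta$ leads to an exponential map from $c$ to the units of $\bS$. We prove that it identifies the two cokernels of $J$ by a computation of Haar measure in Burnside rings.

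We work with $\infty$-categories as in \cite{HA}. Tensor products and modules are $\ell$-complete, and $[\,,\,]$ denotes homotopy classes of maps of spectra. We write $r:ku\to ko$ for realification, $bo=\tau_{\ge1}ko$ and $bso=\tau_{\ge2}ko$. We suppress the signs that arise from rotating cofiber sequences; none of them affects an argument.

\section{Frobenius maps and units}

In this section we define the class $\theta$.

\begin{notation}
For a complete $E_\infty$-ring $R$, let $\pic(R)$ be the completion of the Picard spectrum of complete $R$-modules, and let $\gl(R)$ be the completion of $gl_1R$. Base change along a ring map $\beta$ is written $\beta_!$.

Let $W=W(\Fbar_\ell)$, and let $\bW$ be the spherical Witt vectors of $\Fbar_\ell$ \cite[Ex.\ 5.2.7]{Ell}. This is a complete $E_\infty$-ring with $\pi_*\bW=W\otimes_{\bZ_\ell}\pi_*\bS$ and with a Frobenius automorphism $F$. For $R=\bS$ or $\bW$, every invertible module is a shift of $R$. Therefore
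$$\pi_0\pic(R)=\bZ_\ell,\qquad \tau_{\ge1}\pic(R)=\Sigma\gl(R),\qquad \pi_0\gl(R)=1+\ell\pi_0R,$$
and $\pi_n\gl(R)=\pi_nR$ for $n>0$. The logarithm $\log:W^\times\to W$ is normalized to vanish on roots of unity.

The map $J$ is an isomorphism on $\pi_0$, and it induces $\Omega J:o\to\gl(\bS)$. We write $g/o_\bW$ for the fiber of $ko\to\pic(\bS)\to\pic(\bW)$. The identity component of $\Omega^\infty g/o$ is the completion of $G/O$. Multiplication by $\eta$ lifts uniquely to a map $ko\to o$, and Wood's theorem gives a fiber sequence
\begin{equation}\label{eqn:wood}
ku\xrightarrow{\ r\ }ko\xrightarrow{\ \eta\ }o .
\end{equation}
\end{notation}

\begin{prop}\label{prop:lang}
There is a fiber sequence
$$\gl(\bS)\xrightarrow{\ i\ }\gl(\bW)\xrightarrow{F-1}\gl(\bW),$$
and $\pic(\bS)$ is the connective cover of the homotopy fixed points $\pic(\bW)^{hF}$.
\end{prop}

\begin{proof}
The unit $\bS\to\bW$ is equivariant for the trivial action on $\bS$, so it suffices to look at homotopy groups. The map $x\mapsto x^\ell-x$ on $\Fbar_\ell$ is onto with kernel $\bF_\ell$. By successive approximation, $F-1$ is onto on $W$ with kernel $\bZ_\ell$, and $a\mapsto F(a)/a$ is onto on $1+\ell W$ with kernel $1+\ell\bZ_\ell$. The first of these two exact sequences consists of flat modules, so it remains exact after tensoring with $\pi_n\bS$. Finally, $F$ acts trivially on $\pi_0\pic(\bW)$.
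\end{proof}

\begin{defn}\label{defn:theta}
Let $\partial:\gl(\bW)\to\Sigma\gl(\bS)$ be the connecting map of Proposition \ref{prop:lang}. We use the same letter for its composite with $\Sigma\gl(\bS)\to\pic(\bS)$. Set
$$\lambda=i\circ\Omega J\circ\eta:\ ko\to\gl(\bW),\qquad\quad \theta=\partial\circ\lambda:\ ko\to\pic(\bS).$$
\end{defn}

\begin{prop}\label{prop:theta}
We have $2\lambda=0$ and $\theta\circ r=0$. If $\ell$ is odd, then $\lambda=0$. If $\ell=2$, then $\theta$ becomes zero in $\pic(\bS[\omega])$.
\end{prop}

\begin{proof}
The first two sentences follow from $2\eta=0$ and (\ref{eqn:wood}). The ring $\bS[\omega]=\bW^{hF^2}$ has a fiber sequence as in Proposition \ref{prop:lang}, with $F^2-1$ in place of $F-1$. Let $\partial'$ be its connecting map. Since $F^2-1=(F+1)(F-1)$, base change carries $\partial$ to $\partial'\circ(F+1)$. Since $Fi=i$, we have $(F+1)\lambda=2\lambda=0$.
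\end{proof}

\section{Burnside rings and degrees}

We shall test maps into $\gl(\bW)$ on classifying spaces of finite $\ell$-groups. For such a group $G$, let $A(G)$ be the Burnside ring tensored with $\bZ_\ell$. Carlsson's theorem \cite{Carlsson} gives $\bS^0(BG)=A(G)$. It follows that $\bW^0(BG)=W\otimes_{\bZ_\ell} A(G)$. Indeed $\bW^*=W\otimes_{\bZ_\ell}\bS^*$ on finite skeleta, and modulo each power of $\ell$ the towers of groups $\bS^*$ are towers of finite groups, hence Mittag-Leffler.

For $H\le G$, counting $H$-fixed points defines a ring homomorphism $\phi_H$ from $\bW^0(BG)$ to $W$, the \emph{mark} at $H$. The marks are jointly injective, and $\phi_H\equiv\phi_1\pmod\ell$. The mark $\phi_G$ vanishes on transfers from proper subgroups.

We also use Atiyah's results \cite{Atiyah} that $R(G)\otimes\bZ_\ell\to KU^0(BG)$ is injective and that $KU^{-1}(BG)=0$. The second implies that $o^0(BG)=KO^{-1}(BG)$ is killed by $2$.

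An element $a\in1+\ell W$ is a map of spectra $\bS\to\gl(\bW)$. We write $X\mapsto a^X$ for the induced homomorphism $A(G)\to\gl(\bW)^0(BG)$.

\begin{lemma}\label{lem:marks}
Let $X$ be a finite $G$-set and let $H\le G$. For an $H$-orbit $O\subset X$, write $|O|=\ell^{v(O)}$. Then
$$\phi_H(a^X)=\prod_{O\in X/H}F^{v(O)}(a).$$
\end{lemma}

\begin{proof}
We may assume that $H=G$ and that $X$ is transitive. The element $a^X$ is the value at $a$ of the power operation $P_X:W\to\bW^0(BG)$ associated with $BG\to B\Sigma_{|X|}$. This operation is unital and multiplicative. It is additive modulo transfers from the stabilizers of nonempty proper subsets of $X$ \cite[Ch.\ VIII]{BMMS}, and these stabilizers are proper subgroups. Hence $\phi_G\circ P_X$ is a ring endomorphism of $W$. Modulo $\ell$ it agrees with $\phi_1P_X(a)=a^{|X|}$. A ring endomorphism of $W$ is determined by its reduction, so $\phi_G\circ P_X=F^{v(X)}$.
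\end{proof}

The next proposition says that on a torus all solutions of the Adams Conjecture have the same relative degrees. The second step of its proof is an elementary case of Feshbach's theorem \cite{Feshbach}.

\begin{prop}\label{prop:torus}
Let $k$ be a positive integer prime to $\ell$. Let $T$ be a torus and $G=T[\ell]$. Let $V,V'$ be complex representations of $T$ whose restrictions to $G$ are fixed by $\psi^k$, and put $x=V-V'$. Suppose that $\gamma\in g/o_\bW^0(BT)$ lies over $(\psi^k-1)rx$, and that $u\in\gl(\bW)^0(BG)$ maps to $\gamma|_{BG}$. Then
$$\log\phi_G(u)-\log\phi_1(u)\ =\ \pm(\dim_\bC x^G-\dim_\bC x)\log k.$$
\end{prop}

\begin{proof}
We use the exact sequence $o^0\to\gl(\bW)^0\to g/o_\bW^0\to ko^0$. For a character $L$, the $k$-th power map $S^L\to S^{L^k}$ is an $\ell$-adic equivalence on underlying spheres. It defines an element of $g/o_\bW^0(BT)$ over $(\psi^k-1)rL$. Adding these elements gives $\gamma_0$ over $(\psi^k-1)rx$.

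Choose complex $G$-isomorphisms $\psi^kV\cong V$ and $\psi^kV'\cong V'$. The power maps then become equivariant self-maps of $S^V$ and $S^{V'}$. Their degrees on $H$-fixed points are $k^{\dim V^H}$ and $k^{\dim V'^H}$. So $\gamma_0|_{BG}$ is the image of a unit $u_0$ for which the asserted formula holds.

The difference $\gamma-\gamma_0$ is the image of a unit $w\in\bW^0(BT)$. We claim that $\phi_G(w)=\phi_1(w)$. Let $G_m=T[\ell^m]$ and $H\le G_m$. If $G\subset H$, then $\phi_G$ and $\phi_1$ agree on $G_m/H$. Otherwise $\phi_G(G_m/H)=0$. In that case an $\ell^{m-1}$-th root of an element of $G\smallsetminus H$ has order $\ell^m$ in $G_m/H$, so $\ell^m$ divides $\phi_1(G_m/H)$. Thus $\phi_G\equiv\phi_1\pmod{\ell^m}$ on $\bW^0(BG_m)$. Since $w$ restricts to every $BG_m$, the claim follows.

Finally, $u$ differs from $u_0\cdot w|_{BG}$ by an element in the image of $o^0(BG)$. That element is torsion, so the logarithms of its marks vanish.
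\end{proof}

\begin{cor}\label{cor:degree}
Let $k$ be as above, and let $\gamma:ku\to g/o_\bW$ be a map of spectra lifting $(\psi^k-1)\circ r$. If $a\in1+\ell W$ maps to $\gamma(1)\in\pi_0(g/o_\bW)$, then $\log a=\pm\log k$.
\end{cor}

\begin{proof}
Take $T=S^1$, let $V=\bC^\ell$ be trivial, and let $V'=1+L+\dots+L^{\ell-1}$, where $L$ is the standard character. Then $x|_{BG}$ is the image of $X=\ell-[G/1]$ under $\bS\to ku$. Hence $\gamma(x)|_{BG}$ is the image of $a^X$. By Lemma \ref{lem:marks} and Proposition \ref{prop:torus},
$$(\ell-F)\log a=\pm(\ell-1)\log k=\pm(\ell-F)\log k .$$
The operator $\ell-F$ is injective on $W$, because $F$ preserves valuations.
\end{proof}

\section{Non-existence of additive solutions}

We can now prove the negative part of the main theorem, in a stronger form.

\begin{thm}\label{thm:no-H}
Let $\ell=2$, let $k\equiv\pm3\pmod8$ be a positive integer, and let $n\ge0$. There is no $H$-map $\Omega^\infty\tau_{\ge n}ko\to\Omega^\infty g/o$ lifting $\psi^k-1$. In particular, the map of spectra $J\circ(\psi^k-1):\tau_{\ge n}ko\to\pic(\bS)$ is nonzero.
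\end{thm}

\begin{proof}
Suppose that $\gamma$ is such an $H$-map. Choose $m>n$, and let $T=(S^1)^m$ and $G=\{\pm1\}^m$. Let $L_1,\dots,L_m$ be the standard characters of $T$, and let $\epsilon_1,\dots,\epsilon_m$ be the corresponding real characters of $G$. Put
$$x=\prod_{s=1}^m(1-L_s),\qquad y=\prod_{s=1}^m(1-\epsilon_s).$$
Then $\dim_\bC x=0$, $\dim_\bC x^G=1$, $rx|_G=2y$ and $\psi^ky=y$.

The classes $rx$ and $y$ come from unique reduced classes on the smash products $(\bC P^\infty)^{\wedge m}$ and $(\bR P^\infty)^{\wedge m}$. These spaces are $(m-1)$-connected, so the reduced classes lift uniquely to $\tau_{\ge n}ko$. Pulling back gives lifts $\tilde x$ on $BT$ and $\tilde y$ on $BG$. By uniqueness, $\tilde x|_{BG}=2\tilde y$.

The element $\gamma(\tilde y)$ lies over $(\psi^k-1)y=0$, so it is the image of a unit $u\in A(G)$. Since $\gamma$ is an $H$-map, $\gamma(\tilde x)|_{BG}$ is the image of $u^2$. Proposition \ref{prop:torus} gives
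$$2\bigl(\log\phi_G(u)-\log\phi_1(u)\bigr)=\pm\log k .$$
The marks of $u$ lie in $\bZ_2^\times$, and $\log\bZ_2^\times=4\bZ_2$. So the left side lies in $8\bZ_2$. But $\log k\notin8\bZ_2$, a contradiction.
\end{proof}

\section{Functions on varieties and Galois symmetry}

Our goal here is a multiplicative version of vanishing cohomology on which $\Aut(\bC)$ acts. All varieties are smooth over $\bC$. We write $X^\sigma$ for base change along $\sigma\in\Aut(\bC)$, and we identify a variety with its space of complex points when taking cochains $\bS^X$.

\begin{construct}\label{construct:support}
Consider pairs $(Y,Z)$ of a space and a closed subset. A map $(Y,Z)\to(Y',Z')$ is a continuous map for which the preimage of $Z'$ lies in $Z$. The product of two pairs is $(Y\times Y',Z\times Z')$.

The complement of $Z\times Z'$ is the union of the open sets $(Y\smallsetminus Z)\times Y'$ and $Y\times(Y'\smallsetminus Z')$. By Mayer--Vietoris, the functor
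$$(Y,Z)\ \longmapsto\ \cofib\bigl(\Sigma^\infty_+(Y\smallsetminus Z)\to\Sigma^\infty_+Y\bigr)$$
is symmetric monoidal. Its monoidal structure is determined by that of $\Sigma^\infty_+$ and by these open inclusions. Its dual
$$\bS_Z(Y)=\fib(\bS^Y\to\bS^{Y\smallsetminus Z})$$
is a contravariant lax symmetric monoidal functor.
\end{construct}

The following is Sullivan's observation, in the form used by Clausen \cite{Clausen}.

\begin{prop}\label{prop:etale}
Restrict Construction \ref{construct:support} to varieties $X$ with Zariski closed subsets $Z$, and to algebraic maps. For each $\sigma\in\Aut(\bC)$ there is a natural symmetric monoidal equivalence $\bS_{Z^\sigma}(X^\sigma)\simeq\bS_Z(X)$.
\end{prop}

\begin{proof}
Take the derived global sections of the constant \'etale sheaf of $E_\infty$-rings $\tau_{\le n}\bS$ on $X$, complete at $\ell$, and pass to the limit over $n$. The resulting $E_\infty$-ring depends functorially on the underlying scheme of $X$, and it maps naturally to $\bS^X$. Artin's comparison theorem says that \'etale and singular cohomology agree for finite coefficients \cite[Exp.\ XI]{SGA4}. Applied to the homotopy groups of $(\tau_{\le n}\bS)/\ell$, it shows that this map is an equivalence.

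The projection $X^\sigma\to X$ is an isomorphism of schemes. So $\bS^{X^\sigma}\simeq\bS^X$ as functors to $E_\infty$-rings. These functors carry products to coproducts, so the equivalence is symmetric monoidal. Their values are dualizable, since varieties have finite homotopy type. Hence the symmetric monoidal functor $X\mapsto\Sigma^\infty_+X$ is also invariant under $\sigma$. Construction \ref{construct:support} uses only this functor and Zariski open inclusions.
\end{proof}

\begin{construct}\label{construct:MN}
Let $\cV$ be the category of varieties with a function $f:X\to\bA^1$, with maps over $\bA^1$. It is symmetric monoidal under
$$(X,f)\otimes(Y,g)=(X\times Y,f+g),$$
and $\Aut(\bC)$ acts on it by symmetric monoidal equivalences. Regard $S^1$ as the unit circle in $\bC$, and put
$$Z_f=\{(z,x)\in S^1\times X:\ \mathrm{Re}(zf(x))\le0\}.$$
Define functors on $\cV^{op}$ by
$$M(X,f)=\bS_{f^{-1}(0)}(X),\qquad N(X,f)=\bS_{Z_f}(S^1\times X).$$

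We have $f^{-1}(0)\times g^{-1}(0)\subset(f+g)^{-1}(0)$ and $Z_f\times_{S^1}Z_g\subset Z_{f+g}$. So the identity of $X\times Y$ and the diagonal of $S^1$ define strictly associative, commutative and unital maps of pairs. These make $M$ and $N$ lax symmetric monoidal. The projection $(S^1\times X,Z_f)\to(X,f^{-1}(0))$ is a map of pairs compatible with these structures. It gives a lax symmetric monoidal transformation $M\to N$.

The value of $N$ on the unit object is the $E_\infty$-ring
$$\bD=\bS^{S^1},$$
so $N$ lifts to a lax symmetric monoidal functor with values in $\bD$-modules.
\end{construct}

Although $N$ is defined by a real inequality, it is determined by $M$.

\begin{thm}\label{thm:galois}
For each $\sigma\in\Aut(\bC)$ there are an automorphism $\alpha$ of the $E_\infty$-ring $\bD$ and an equivalence $N\circ\sigma\simeq\alpha_!\circ N$ of lax symmetric monoidal functors from $\cV^{op}$ to $\bD$-modules.
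\end{thm}

\begin{proof}
Let $\cP$ be the category of functors from $\cV^{op}$ to complete spectra, with Day convolution. Its commutative algebras are the lax symmetric monoidal functors \cite[\S2.2.6]{HA}. The forgetful functor $p$ from $\cV$ to varieties has the right adjoint $q(X)=(X\times\bA^1,\mathrm{pr}_2)$. Call $E\in\cP$ \emph{local} if $E\circ q=0$.

A shear gives $q(X)\otimes(Y,g)\cong q(X\times Y)$. So the presheaves represented by the objects $q(X)$ generate a localizing tensor ideal, whose right orthogonal consists of the local objects. Localization is therefore compatible with the monoidal structure \cite[Prop.\ 2.2.1.9]{HA}. In particular, a map of commutative algebras which is a localization of underlying objects is initial among maps to local commutative algebras. We claim that $M\to N$ is such a map.

First, $N$ is local. The open set $\{(z,t):\mathrm{Re}(zt)>0\}\subset S^1\times\bC$ is a bundle of half planes over $S^1$, so its inclusion is a homotopy equivalence. Hence $N(q(X))=0$.

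Next, the complement of $Z_f$ is a bundle of open half circles over $X\smallsetminus f^{-1}(0)$. So the fiber of $M(X,f)\to N(X,f)$ is naturally equivalent to
$$D(X)=\fib(\bS^X\to\bS^{S^1\times X}).$$
In other words, the fiber of $M\to N$ is $p^*D$. The functor $p^*$ is left adjoint to $q^*$, so $\Map(\Sigma^np^*D,E)=\Map(\Sigma^nD,E\circ q)$ is contractible for all local $E$ and all $n$. This proves the claim.

Precomposition with $\sigma$ is a symmetric monoidal automorphism of $\cP$ that preserves local objects. By Proposition \ref{prop:etale}, $M\circ\sigma\simeq M$ as commutative algebras. Hence $N\circ\sigma\simeq N$ as commutative algebras. Evaluating at the unit object gives $\alpha$, and lifting to modules gives the assertion.
\end{proof}

\section{Quadratic forms and the $J$-homomorphism}

Throughout this section $\ell=2$. We compute $N$ on quadratic forms, and we determine how the answer depends on an augmentation of $\bD$.

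\begin{notation}
Let $\cQ$ be the discrete groupoid of nondegenerate complex quadratic spaces $(V,Q)$ under orthogonal sum. There is an evident symmetric monoidal functor $\cQ\to\cV$, which commutes with $\Aut(\bC)$. Let $\cQ^{top}$ be the same groupoid with its analytic topology, and let $\cE$ be the topological groupoid of Euclidean spaces. Complexification $E\mapsto E_\bC$ is a symmetric monoidal equivalence $\cE\to\cQ^{top}$, since $O(n)\simeq O_n(\bC)$. We identify each groupoid with its opposite by inverting arrows.

Let $\xi$ be the M\"obius line bundle on $S^1$, with fibers $\xi_z=\{w\in\bC: zw^2\in\bR_{\ge0}\}$. For $E\in\cE$, let $\cL_E$ be the local system of spectra on $S^1$ whose stalk at $z$ is the dual of $\Sigma^\infty S^{E\otimes\xi_z}$. We write $\Gamma$ for global sections over $S^1$, and $\ev_z:\bD\to\bS$ for evaluation at $z$.
\end{notation}

\begin{prop}\label{prop:nu}
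The restriction of $N$ to $\cQ$ extends to a symmetric monoidal functor from $\cQ^{top}\simeq\cE$ to invertible $\bD$-modules. Let $\nu:ko\to\pic(\bD)$ be the induced map of spectra. The loop $z\mapsto(\ev_z)_!\circ\nu$ in $\Map(ko,\pic(\bS))$ is based at $-J$ and represents the class $J\circ\eta\in[\Sigma ko,\pic(\bS)]$.
\end{prop}

\begin{proof}
The pair $(S^1\times V,Z_Q)$ and the structure maps of Construction \ref{construct:MN} depend continuously on isometries. So $N$ extends to $\cQ^{top}$ as a lax symmetric monoidal functor.

Let $V=E_\bC$. Choose $w$ with $zw^2=1$. For $a,b\in E$ we have
$$\mathrm{Re}\bigl(zQ(w(a+ib))\bigr)=|a|^2-|b|^2 .$$
So the complement of $Z_Q$ deforms fiberwise onto the nonzero vectors of the subbundle $E\otimes\xi\subset S^1\times V$. The inclusion of this subbundle, with support its zero section, is a map of pairs compatible with sums. It gives a lax symmetric monoidal equivalence $N(E_\bC)\simeq\Gamma(\cL_E)$.

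The functor $\Gamma$ from local systems to $\bD$-modules has a symmetric monoidal left adjoint $\Gamma^*$, which sends $P$ to the local system $z\mapsto(\ev_z)_!P$. Since $\Gamma$ is the fiber of $t-1$, where $t$ is the monodromy, it preserves colimits. The unit of the adjunction is an equivalence on $\bD$, and therefore on all modules.

Call a local system $\cL$ unipotent if $t-1$ is locally nilpotent on $\pi_*(\cL/2)$. The unipotent local systems form a localizing subcategory which contains the constant system, and so contains the image of $\Gamma^*$. On this subcategory $\Gamma$ is conservative, because a locally nilpotent automorphism acts on the zero group. Hence $\Gamma$ is a symmetric monoidal equivalence from unipotent local systems to $\bD$-modules.

The monodromy of $\cL_E$ and of its inverse is $\pm1$, and $4$ kills $\pi_*(\bS/2)$. So these systems are unipotent. Thus $E\mapsto\Gamma(\cL_E)$ is symmetric monoidal with invertible values, and $\Gamma^*\Gamma(\cL_E)\simeq\cL_E$. The loop in question is therefore $z\mapsto-J\circ(-\otimes\xi_z)$. The loop $\xi$ represents $\eta\in\pi_1ko$, which has order $2$.
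\end{proof}

\begin{lemma}\label{lem:points}
Let $\cX$ be the space of $E_\infty$-maps $\bD\to\bW$. The map $S^1\to\cX$ given by $z\mapsto\ev_z$ identifies $\cX$ with the completion $K(\bZ_2,1)$ of $S^1$.
\end{lemma}

\begin{proof}
Let $B=\bD\otimes\Fbar_2=C^*(S^1;\Fbar_2)$. Mandell's theorem \cite{Mandell} says that the space of $E_\infty$-$\Fbar_2$-algebra maps from the cochains of a connected nilpotent space of finite type to $\Fbar_2$ is the $2$-completion of that space. So the assertion holds with $\Fbar_2$ in place of $\bW$.

The cotangent complex of $B$ over $\Fbar_2$ vanishes at the standard augmentation (compare \cite[\S2.4]{DAG}). Indeed, its suspension is the cotangent complex of $\Fbar_2\otimes_B\Fbar_2$ at the origin. We have $B=\varinjlim_m C^*(B\bZ/2^m;\Fbar_2)$, so by Eilenberg--Moore this tensor product is the ring of locally constant functions $\bZ_2\to\Fbar_2$. That ring is a filtered colimit of \'etale algebras. All augmentations of $B$ are homotopic, so the cotangent complex vanishes at each of them.

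The map $\bW\to\Fbar_2$ is a limit of square-zero extensions by shifts of $W$-modules of finite length \cite[\S7.4.1]{HA}. Hence every map $\bD\to\Fbar_2$ has a contractible space of lifts to $\bW$.
\end{proof}

\begin{prop}\label{prop:two-values}
For every $E_\infty$-map $\beta:\bD\to\bS$, the class $\beta_!\circ\nu$ equals $-J$ or $-J+\theta$.
\end{prop}

\begin{proof}
Let $\cY=\Map(ko,\pic(\bW))$. The map $\Theta:\cX\to\cY$ given by $\beta'\mapsto\beta'_!\circ\nu$ is $F$-equivariant. By Proposition \ref{prop:lang}, $\cY^{hF}=\Map(ko,\pic(\bS))$.

The maps $\beta$ and $\ev_1$ determine points of $\cX^{hF}$, whose images in $\cY^{hF}$ are $\beta_!\circ\nu$ and $-J$. Since $\cX$ is connected, the boundary map $\pi_1(\cX,\ev_1)\to\pi_0(\cX^{hF})$ is onto. Choose $t\in\pi_1\cX=\bZ_2$ mapping to the class of $\beta$. By naturality of the boundary map,
$$\beta_!\circ\nu+J\ =\ \partial\circ\Theta_*(t),\qquad\text{where}\quad \Theta_*:\bZ_2\to\pi_1\cY=[ko,\gl(\bW)].$$

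By Proposition \ref{prop:nu}, $\Theta_*(1)=\lambda$. So $\Theta_*$ kills $2\bZ$. The group $2\bZ_2/2\bZ$ is $2$-divisible, and a homotopy group of a $2$-complete spectrum has no nonzero $2$-divisible subgroup. So $\Theta_*$ kills $2\bZ_2$, and $\Theta_*(t)$ is $0$ or $\lambda$.
\end{proof}

\section{Adams operations}

It remains to relate the Galois action on quadratic forms to the Adams operations. Here $\ell$ is any prime, and $\mathbf K(-)$ denotes the completed spectrum of a symmetric monoidal groupoid. We use three known results.
\begin{enumerate}
\item The map $K(\bC)\to ku$ is an equivalence after completion (Suslin \cite{Suslin}).
\item The map $\mathbf K(\cQ)\to\mathbf K(\cQ^{top})=ko$ is an equivalence (Karoubi \cite{Kar1,Kar2}).
\item The ring $[KO,KO]$ is the algebra $\bZ_\ell[[\bZ_\ell^\times/\{\pm1\}]]$ of measures, with the point mass at $k$ corresponding to $\psi^k$ (see \cite{HM}).
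\end{enumerate}

\begin{prop}\label{prop:adams}
For every $k\in\bZ_\ell^\times$ there is $\sigma\in\Aut(\bC)$ whose action on $\mathbf K(\cQ)\simeq ko$ is homotopic to $\psi^k$.
\end{prop}

\begin{proof}
The group $\Aut(\bC)$ acts on the completion $ku$ of $K(\bC)$ by ring maps. It acts on $\pi_2ku$, the Tate module of $\bC^\times$, through the cyclotomic character, which is onto. Choose $\sigma$ acting on $\pi_2ku$ by $k$.

Forgetting the quadratic form gives an equivariant map $\mathbf K(\cQ)\to K(\bC)$. This map is complexification $ko\to ku$, which is injective on $\pi_{4n}$. So $\sigma$ acts on $\pi_{4n}ko$ by $k^{2n}$ for all $n\ge0$.

Since $KO$ is the $K(1)$-localization of $ko$, we have $[ko,ko]=[ko,KO]=[KO,KO]$. A measure acts on $\pi_{4n}$ by its integral against $x^{2n}$. Even polynomials are dense in the continuous functions on $\bZ_\ell^\times/\{\pm1\}$, so these integrals determine the measure.
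\end{proof}

\section{The real Stable Adams Conjecture}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ell=2$. Given $k$, choose $\sigma$ as in Proposition \ref{prop:adams} and $\alpha$ as in Theorem \ref{thm:galois}. Restrict the equivalence of that theorem to $\cQ$ and pass to spectra. By Proposition \ref{prop:nu}, this gives $\nu\circ\psi^k=\alpha_!\circ\nu$. Composing with $(\ev_1)_!$ gives
$$-J\circ\psi^k\ =\ (\ev_1\circ\alpha)_!\circ\nu .$$
By Proposition \ref{prop:two-values} and the relation $2\theta=0$, the class $J\circ\psi^k$ is $J$ or $J+\theta$.

Thus the orbit of $J$ under the action of $\bZ_2^\times$ on $[ko,\pic(\bS)]$ has at most two elements. By Theorem \ref{thm:no-H}, the stabilizer does not contain $3$. So it has index $2$, and it contains the group of squares $1+8\bZ_2$. It also contains $-1$, since $\psi^{-1}$ is the identity of $ko$. Hence the stabilizer is $\{k\equiv\pm1\pmod 8\}$. This proves the formula.

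In particular $\theta=J\circ(\psi^3-1)$. By Theorem \ref{thm:no-H}, this class is nonzero on every $\tau_{\ge n}ko$. The other properties of $\theta$ are in Proposition \ref{prop:theta}.

Now let $\ell$ be odd. By Proposition \ref{prop:etale}, the symmetric monoidal functor $(V,Q)\mapsto\bS_{\{0\}}(V)$ on $\cQ$ is invariant under $\Aut(\bC)$. Since $E_\bC=E\oplus E$ as a real vector space, this functor induces $-2J$. Proposition \ref{prop:adams} gives $2J\circ\psi^k=2J$, and $2$ is invertible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The homotopy groups of $bsg$ are finite. So $bsg[1/k]$ is the product, over the primes $\ell\nmid k$, of the complete spectra $\tau_{\ge2}\pic(\bS)$. Maps from a $2$-connective spectrum to $\tau_{\ge2}\pic(\bS)$ are the same as maps to $\pic(\bS)$. Now apply Theorem \ref{thm:main} at each such $\ell$.
\end{proof}

\section{The cokernel of $J$}

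From now on $\ell$ is any prime, and $k$ is a positive integer which topologically generates $\bZ_\ell^\times/\{\pm1\}$. Then $\frac12\log k\in\ell\,\bZ_\ell^\times$. Theorem \ref{thm:main} and Proposition \ref{prop:theta} give, at every prime,
$$J\circ(\psi^k-1)=\partial\circ\lambda .$$

Let $\bL=L_{K(1)}\bS$, the fiber of $\psi^k-1$ on $KO$. Then $j=\tau_{\ge0}\bL$ is the fiber of $\psi^k-1:ko\to bo$. We have $c=\tau_{\ge1}\fib(\bS\to j)$, and we put $C=\Omega^\infty c$ and $\slS=\tau_{\ge1}\gl(\bS)$. We collect the classical results that we need.

\begin{thm}\label{thm:classical}
\begin{enumerate}
\item The map $\pi_n\bS\to\pi_nj$ is injective for $n\le1$ and onto for $n\ge2$. Its cokernel is finite for every $n$. So $\pi_nc$ is its kernel for $n\ge1$.
\item For $n\ge1$, the composite $\pi_no\xrightarrow{\Omega J}\pi_n\bS\to\pi_nj$ has kernel $(\psi^k-1)\pi_no$.
\item Let $x\in\pi_nj$, with $n\ge2$, have nonzero image in $\pi_nko$. Then $\ell=2$, and either $n\equiv1\pmod8$ and $\eta^2x\ne0$, or $n\equiv2\pmod 8$ and $\eta x\neq0$.
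\item The map $C\to\Omega_0^\infty\bS$ has a left homotopy inverse.
\item The spectrum $\Sigma^\infty C$ is $K(1)$-acyclic.
\end{enumerate}
\end{thm}

For (1)--(3), see \cite{Adams4}, \cite{Quillen}, \cite[\S4]{Bousfield} and \cite[\S8]{Ravenel}. Statement (4) is Sullivan's splitting of the space $SG\simeq\Omega^\infty_0\bS$; see \cite[Chs.\ V, VIII]{May} and \cite[Ch.\ 5]{MM}. Statement (5) is the theorem of Hodgkin and Snaith \cite{HS}.

\begin{construct}\label{construct:delta}
The map $[ko,\Sigma\gl(\bS)]\to[ko,\pic(\bS)]$ is injective. So the middle square below commutes, and we extend it to a map of cofiber sequences:
\begin{equation}\label{eqn:h}
\xymatrix{
j\ar[r]\ar[d]_{\fh} & ko\ar[r]^-{\psi^k-1}\ar[d]^\lambda & bo\ar[r]^-{\Sigma\iota}\ar[d]^J & \Sigma j\ar[d]^{\Sigma\fh}\\
\gl(\bW)\ar[r]^{F-1} & \gl(\bW)\ar[r]^-\partial & \Sigma\gl(\bS)\ar[r]^{\Sigma i} & \Sigma\gl(\bW).}
\end{equation}
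In particular $\fh\circ\iota=i\circ\Omega J$. Let $h=\fh(1)\in1+\ell W$. Choose $g\in1+\ell W$ with $F(g)=hg$. Then the left square below commutes, and we again extend:
\begin{equation}\label{eqn:g}
\xymatrix{
\bS\ar[r]\ar[d]_g & j\ar[r]\ar[d]^{\fh} & j/\bS\ar[r]\ar[d]^\delta & \Sigma\bS\ar[d]^{\Sigma g}\\
\gl(\bW)\ar[r]^{F-1} & \gl(\bW)\ar[r]^-\partial & \Sigma\gl(\bS)\ar[r]^{\Sigma i} & \Sigma\gl(\bW).}
\end{equation}
We also write $\delta$ for the resulting map to $\pic(\bS)$. The two diagrams give
\begin{equation}\label{eqn:commutes}
\delta\circ\kappa\ =\ \partial\circ\fh\circ\iota\circ\eta\ =\ \partial\circ\lambda\ =\ J\circ(\psi^k-1).
\end{equation}
We define the \emph{exponential} $\exp:c\to\slS$ to be the connected cover of $\Sigma^{-1}\delta$. By (\ref{eqn:g}), its composite with $i$ is $c\to\bS\xrightarrow{g}\gl(\bW)$.
\end{construct}

\begin{lemma}\label{lem:h}
We have $\log h=\pm\frac12\log k$. In particular, $\log h$ lies in $\ell\,\bZ_\ell^\times$ and is fixed by $F$.
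\end{lemma}

\begin{proof}
The spectrum $g/o_\bW$ is the fiber of $\Sigma i\circ J:bo\to\Sigma\gl(\bW)$. So the right square of (\ref{eqn:h}) induces a map of fibers $\gamma:ko\to g/o_\bW$ which lifts $\psi^k-1$. The restriction of $\gamma$ to $j$ is $\fh$ followed by $\gl(\bW)\to g/o_\bW$. Hence $\gamma r(1)=2\gamma(1)$ is the image of $h^2$. Apply Corollary \ref{cor:degree} to $\gamma\circ r$.
\end{proof}

For a finite $\ell$-group $G$, let $K(G)\subset A(G)$ consist of the elements whose marks at all cyclic subgroups vanish. The remaining marks identify $K(G)\otimes\bQ$ with $\bQ_\ell^d$, where $d$ is the number of conjugacy classes of noncyclic subgroups. For $H\le G$, define a linear form on $A(G)$ by its values on $G$-sets,
$$\Lambda_H(X)=\sum_{O\in X/H}v(O).$$
On $K(G)$ this is, up to sign, the valuation of a regulator constant in the sense of \cite{DD}. The polynomial in the next proof also governs Rezk's logarithm \cite{Rezk}.

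\begin{lemma}\label{lem:det}
The endomorphism $\Lambda=(\Lambda_H)_{H\ \mathrm{noncyclic}}$ of $K(G)\otimes\bQ=\bQ_\ell^d$ has determinant in $\ell^{-d}\,\bZ_\ell^\times$.
\end{lemma}

\begin{proof}
The form $\Lambda_H$ factors through $A(H)$, so it is a linear combination of the marks at subgroups of $H$. Thus $\Lambda$ is triangular when subgroups are ordered by size. The coefficient of $\phi_H$ in $\Lambda_H$ is $\Lambda_H(e_H)$, where $e_H\in A(H)\otimes\bQ$ has mark $1$ at $H$ and mark $0$ at all proper subgroups. By \cite{Gluck},
$$e_H=\sum_{H'\le H}\frac{\mu(H',H)}{[H:H']}\,[H/H'],$$
where $\mu$ is the M\"obius function of the subgroup lattice.

By Hall's formula \cite{Hall}, $\mu(H',H)=(-1)^n\ell^{\binom n2}$ if $H'$ contains the Frattini subgroup and has index $\ell^n$, and $\mu(H',H)=0$ otherwise. Let $s$ be the rank of the Frattini quotient of $H$. Then $s\ge2$, because $H$ is not cyclic. Put
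$$P(t)\ =\ \sum_{n=0}^s(-1)^n\ell^{\binom n2-n}\binom sn_{\!\ell}t^n\ =\ \prod_{n=0}^{s-1}(1-\ell^{n-1}t),$$
the second equality being Gauss's binomial theorem. Then
$$\Lambda_H(e_H)=P'(1)=-(1-\ell^{-1})\prod_{n=2}^{s-1}(1-\ell^{n-1}),$$
and this has valuation $-1$.
\end{proof}

\begin{thm}\label{thm:exp}
For $n\ge1$, the map $\exp_*:\pi_nc\to\pi_n\slS=\pi_n\bS$ is injective, and its image is the kernel of $\pi_n\bS\to\pi_nj$.
\end{thm}

\begin{proof}
Subtracting $1$ identifies $\Omega^\infty\slS$ with $\Omega_0^\infty\bS$. By Theorem \ref{thm:classical}(5), the pointed map $\Omega^\infty\exp-1:C\to\Omega^\infty_0\bS$ becomes null in $\Omega^\infty j=\Omega^\infty\bL$. So it lifts to a pointed map of spaces $e:C\to C$. By Theorem \ref{thm:classical}(1), it suffices to show that $e$ is an equivalence.

\emph{Step 1: the lattice $C(G)$.} Let $G$ be a finite $\ell$-group, and let $C(G)=c^0(BG)$. By Theorem \ref{thm:classical}(4), $C(G)$ is a subgroup of $A(G)$. Its elements vanish in $KU^0(BG)$, so their characters vanish. Hence $C(G)\subset K(G)$.

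Conversely, let $X\in K(G)$. Then $2X$ vanishes in $ko^0(BG)$. Since $2$ kills $o^0(BG)$, the element $4X$ vanishes in $j^0(BG)$. The cofiber of $c\to\fib(\bS\to j)$ has at most two nonzero homotopy groups, both finite. So a fixed power of $\ell$ carries $K(G)$ into $C(G)$. Thus $C(G)$ is a lattice in $\bQ_\ell^d$. It lies in $(\ell\bZ_\ell)^d$, because all marks are congruent to $\phi_1=0$.

\emph{Step 2: $e$ is onto on $C(G)$.} The exponential induces a homomorphism
$$\exp:\ C(G)\longrightarrow(1+\ell\bZ_\ell)^d,\qquad X\longmapsto g^X=1+e(X).$$
Its image lies in $1+C(G)$. By Lemma \ref{lem:h}, $\log F^n(g)=\log g+n\log h$. So Lemma \ref{lem:marks} gives
$$\log\phi_H(g^X)=|X/H|\log g+\Lambda_H(X)\log h$$
for $G$-sets $X$. Both sides are additive, hence $\bZ_\ell$-linear, so the formula holds on all of $A(G)$.

The orbit count $|X/H|$ is an average of marks at cyclic subgroups, so it vanishes on $K(G)$. Therefore $\log\circ\exp$ is the restriction of the linear map $(\log h)\Lambda$. By Lemmas \ref{lem:h} and \ref{lem:det}, the determinant of this map is a unit. In particular $\exp$ is injective on $C(G)$.

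Let $\vol$ be additive Haar measure on $\bQ_\ell^d$. It is preserved by multiplication by elements of $(\bZ_\ell^\times)^d$, and by the bijection $\log:(1+\ell^2\bZ_\ell)^d\to(\ell^2\bZ_\ell)^d$. The exponential carries $\ell\,C(G)$ into $(1+\ell^2\bZ_\ell)^d$. So $\exp(\ell\,C(G))$ is a compact open subgroup of the same measure as $\ell\,C(G)$. Counting cosets and using injectivity, we find that $\exp(C(G))$ is compact and that
$$\vol\bigl(\exp(C(G))\bigr)=\vol\bigl(C(G)\bigr)=\vol\bigl(1+C(G)\bigr).$$
Its complement in $1+C(G)$ is an open set of measure zero, and so is empty. Hence $e:C(G)\to C(G)$ is onto.

\emph{Step 3: $e$ is an equivalence.} By the Barratt--Priddy--Quillen theorem, $H_*(\Omega_0^\infty\bS;\bF_\ell)$ is the colimit of the groups $H_*(B\Sigma_n;\bF_\ell)$. The homology of a Sylow $\ell$-subgroup maps onto each of these. By Theorem \ref{thm:classical}(4), every class in $H_*(C;\bF_\ell)$ therefore lies in the image of some map $BG\to C$, with $G$ a finite $\ell$-group. By Step 2, that map factors through $e$ up to homotopy. So $e$ is onto in mod $\ell$ homology.

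The space $C$ is simply connected, and its homotopy groups are finite $\ell$-groups. So its mod $\ell$ homology is finite in each degree. Hence $e$ is a homology isomorphism, and therefore an equivalence.
\end{proof}

\section{The fiber of the $J$-homomorphism}\label{sec:fiber}

We begin with the fiber of $\kappa$.

\begin{lemma}\label{lem:kappa}
There is a fiber sequence $ku\to\fib(\kappa)\to ibo$ whose first map lifts $r$. This first map is an isomorphism on $\pi_n$ for $n\le1$.
\end{lemma}

\begin{proof}
The cofiber of $\iota$ is $ko$. So the cofibers of $o\to j/\bS$ and of $\bS\to ko$ are both the cofiber of $o\oplus\bS\to j$. Hence the fiber of $o\to j/\bS$ is $ibo$. The fiber of $\eta$ is $ku$ by (\ref{eqn:wood}), and $\kappa$ is the composite of these two maps. This gives the fiber sequence. Finally $ibo$ is $2$-connected, because $\bS\to ko$ is an isomorphism on $\pi_n$ for $n\le2$ and $\pi_3ko=0$.
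\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
By (\ref{eqn:commutes}) the square commutes up to homotopy. Choose any homotopy, and let $\Psi:\fib(\kappa)\to g/o$ be the induced map of vertical fibers. Both spectra are connective. We show that $\Psi$ is an isomorphism on homotopy groups.

\emph{Degrees $n\ge2$.} Applying $\tau_{\ge2}$ to the square gives
$$\xymatrix{bso\ar[r]^-{\psi^k-1}\ar[d] & bso\ar[d]^J\\ \Sigma c\ar[r]^-{\Sigma\exp} & \Sigma\,\slS .}$$
The vertical maps are onto on $\pi_2$, so their fibers are the $2$-connective covers of $\fib(\kappa)$ and $g/o$. It therefore suffices to show that this square is cartesian.

Let $j'$ be the fiber of $\psi^k-1$ on $bso$, with connecting map $\iota':\Sigma^{-1}bso\to j'$. Let $Y$ be the cofiber of $\exp$. The square induces a map $f:j'\to Y$, and $f\circ\iota'$ is $\Omega J$ followed by $\slS\to Y$. We must show that $f$ is an equivalence.

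By Theorem \ref{thm:exp}, $\pi_nY$ is the image of $\pi_n\bS\to\pi_nj$ for $n\ge1$. So $\pi_nj'$ and $\pi_nY$ are both isomorphic to $\pi_nj$ for $n\ge2$. For $n=1$, both have order $2$ if $\ell=2$, and both vanish otherwise. For $n\le0$ both vanish. These groups are finite, so it suffices to prove that $f_*$ is injective.

By Theorem \ref{thm:classical}(2), $f_*$ is injective on the image of $\iota'_*$. Let $x\in\pi_nj'$ lie outside this image. Then $x$ has nonzero image in $\pi_nbso$. By Theorem \ref{thm:classical}(3), either $\eta x$ or $\eta^2x$ is a nonzero element in a degree congruent to $3$ modulo $8$. In such degrees $\pi_*bso=0$, so this element lies in the image of $\iota'_*$, and $f_*$ does not kill it. Since $f$ is a map of spectra, $f_*(x)\ne0$.

\emph{Degree $1$.} By Lemma \ref{lem:kappa}, $\pi_1\fib(\kappa)=0$. Also $\pi_1(g/o)=0$, because $J$ is onto on $\pi_2$ and injective on $\pi_1$.

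\emph{Degree $0$.} By Lemma \ref{lem:kappa}, $\pi_0\fib(\kappa)=\pi_0ku=\bZ_\ell$. The group $\pi_0(g/o)$ is the quotient of $1+\ell\bZ_\ell$ by its torsion subgroup, and $\log$ identifies it with $(\log k)\bZ_\ell$. The composite $ku\to\fib(\kappa)\to g/o$ lifts $(\psi^k-1)\circ r$. Apply Corollary \ref{cor:degree} to its composite with $g/o\to g/o_\bW$. It shows that $1\in\pi_0ku$ goes to $\pm\log k$, which is a generator.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
Part (1) follows from Theorem \ref{thm:square} and Lemma \ref{lem:kappa}; for the second sentence, pass to connected covers. Part (3) holds because $\eta$, and hence $\kappa$, is null when $\ell$ is odd.

For (2), we first show that $\Map(c,gl_1\bL)$ is contractible. The spectrum $c$ is the realization of its bar resolution, whose terms are $\Sigma^\infty Q^nC$ with $Q=\Omega^\infty\Sigma^\infty$. Each $Q^nC$ is connected. It is also $K(1)$-acyclic, by Theorem \ref{thm:classical}(5) and the Snaith splitting. The identity component of $\Omega^\infty gl_1\bL$ is equivalent to that of $\Omega^\infty\bL$. So the space of pointed maps from $Q^nC$ to $\Omega^\infty gl_1\bL$ is contractible, and the claim follows by taking the limit.

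Consequently $\exp$ lifts to a map $c\to c_\otimes$. The group $\pi_nc_\otimes$ is the kernel of $\pi_n\bS\to\pi_nj$ for $n\ge1$. By Theorem \ref{thm:exp}, the lift is an equivalence.
\end{proof}

\section{Concluding remarks}

The congruence in Theorem \ref{thm:main} has an arithmetic meaning. Take $\ell=2$ and $k=3$. Lemma \ref{lem:h} shows that $h^2=\pm3^{\pm1}$, and squares of elements of $1+2W$ lie in $1+4W$. So $h^{\pm1}$ is a square root of $-3$, that is, a quadratic Gauss sum of $\bF_3$. The complex Adams homotopy has degree $k$ on the sphere of a complex line, and a real one must have a square root of $\pm k$ as its degree on the sphere of a real line. Such a square root exists in $\bZ_2$ exactly when $k\equiv\pm1\pmod8$, and it always exists in $\bZ_2[\omega]$. Theorem \ref{thm:main} says that this is the only obstruction.

We note two limits of what has been proved. We construct a homotopy for each $k$ separately, and we do not claim that these homotopies assemble into a coherent action of $\bZ_\ell^\times$. Also, Corollary \ref{cor:structure}(1) gives a fibration of the kind that Miller and Priddy expected, but we have not compared its maps with those constructed in \cite{MP}.

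\begin{thebibliography}{99}

\bibitem{Adams1} J. F. Adams, \emph{On the groups $J(X)$, I}, Topology 2 (1963).

\bibitem{Adams4} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).

\bibitem{SGA4} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{SGA 4, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{Atiyah} M. F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES 9 (1961).

\bibitem{BK} P. Bhattacharya, N. Kitchloo, \emph{The $p$-local stable Adams conjecture: Erratum}, arXiv:1803.11014.

\bibitem{Bousfield} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem{BMMS} R. Bruner, J. P. May, J. McClure, M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem{Carlsson} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

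\bibitem{Car1} S. Carmeli, \emph{On the strict Picard spectrum of commutative ring spectra}, arXiv:2208.03073.

\bibitem{Car2} S. Carmeli, \emph{On the non-existence of $J$-homomorphisms of higher height}, arXiv:2309.12734.

\bibitem{Clausen} D. Clausen, \emph{$p$-adic $J$-homomorphisms and a product formula}, arXiv:1110.5851.

\bibitem{CLM} F. Cohen, T. Lada, J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{DD} T. Dokchitser, V. Dokchitser, \emph{Regulator constants and the parity conjecture}, Invent. Math. 178 (2009).

\bibitem{Feshbach} M. Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology 26 (1987).

\bibitem{F80} E. M. Friedlander, \emph{The infinite loop Adams conjecture via classification theorems for $\mathcal F$-spaces}, Math. Proc. Cambridge Philos. Soc. 87 (1980).

\bibitem{F23} E. M. Friedlander, \emph{Reformulation of the stable Adams conjecture}, arXiv:2310.14425.

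\bibitem{F26} E. M. Friedlander, \emph{The stable Adams conjecture}, arXiv:2608.23797.

\bibitem{Gluck} D. Gluck, \emph{Idempotent formula for the Burnside algebra with applications to the $p$-subgroup simplicial complex}, Illinois J. Math. 25 (1981).

\bibitem{HM} R. Hahn, S. Mitchell, \emph{Iwasawa theory for $K(1)$-local spectra}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Hall} P. Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. 7 (1936).

\bibitem{HS} L. Hodgkin, V. Snaith, \emph{The $K$-theory of some more well-known spaces}, Illinois J. Math. 22 (1978).

\bibitem{Kar1} M. Karoubi, \emph{Homology of the infinite orthogonal and symplectic groups over algebraically closed fields}, Invent. Math. 73 (1983).

\bibitem{Kar2} M. Karoubi, \emph{Relations between algebraic $K$-theory and Hermitian $K$-theory}, J. Pure Appl. Algebra 34 (1984).

\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

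\bibitem{DAG} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{Ell} J. Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem{Madsen} I. Madsen, \emph{On the action of the Dyer--Lashof algebra in $H_*(G)$}, Pacific J. Math. 60 (1975).

\bibitem{MM} I. Madsen, R. J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton, 1979.

\bibitem{Mandell} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001).

\bibitem{May} J. P. May, with F. Quinn, N. Ray and J. Tornehave, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

\bibitem{MP} H. R. Miller, S. B. Priddy, \emph{On $G$ and the stable Adams conjecture}, in Geometric applications of homotopy theory II, Lecture Notes in Math. 658, Springer, 1978.

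\bibitem{Quillen} D. Quillen, \emph{The Adams conjecture}, Topology 10 (1971).

\bibitem{Ravenel} D. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

\bibitem{Rezk} C. Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Sul} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

\bibitem{Suslin} A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem{Yuan} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023).

\end{thebibliography}

\end{document}
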